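\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\ps}[1]{\langle #1\rangle}
\newcommand{\br}[1]{[\![#1]\!]}
\newcommand{\sln}{\mathfrak{sl}}

\title[The bulk-boundary structure constant of Toda CFT]{Integrability of the $\sln_n$ boundary Toda conformal field theory: the Neumann bulk-boundary structure constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the correlation function of a generic bulk field and a semi-degenerate boundary field in the probabilistic $\sln_n$ Toda Conformal Field Theory with Neumann boundary conditions. The bulk cosmological constants are positive and the boundary ones vanish. The answer is a product of double Gamma functions, valid for every $n$ and every coupling constant $\gamma\in(0,\sqrt2)$. For $n\geq3$ we know of no earlier prediction for it.

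A first shift equation comes from a degenerate bulk insertion. In place of the usual dual degenerate field, we obtain the second one by embedding the $\sln_n$ theory into the $\sln_{n+2}$ theory in two different ways.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Structure constants of boundary Toda CFT}

\subsubsection{The conformal bootstrap}
The method of Belavin--Polyakov--Zamolodchikov \cite{BPZ} (BPZ) reduces a two-dimensional conformal field theory (CFT) to its spectrum and a few \emph{structure constants}. On a surface with boundary one of them is the bulk-boundary correlator, which couples the fields in the interior to those on the boundary. For Liouville theory these constants are now known rigorously. Starting from the probabilistic construction \cite{DKRV,HRV}, the DOZZ formula was proved in \cite{KRV} and the one-point function of the disk was computed in \cite{ARS}. The remaining boundary constants, including Hosomichi's integral formula \cite{Hos} for the bulk-boundary correlator, were obtained in \cite{ARSZ}.

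\subsubsection{Toda conformal field theories}
Toda theories are the higher-rank analogues of Liouville theory. Let $(\epsilon_j)$ be the canonical basis of $\R^n$, and let $h_j$ be the projection of $\epsilon_j$ on $\mathfrak a=\{x:\sum x_j=0\}$. The simple roots and fundamental weights of $\sln_n$ are $e_i=h_i-h_{i+1}$ and $\omega_i=h_1+\dots+h_i$, with $\omega_0=\omega_n=0$. Up to curvature terms, the Toda action of a field $\phi$ with values in $\mathfrak a$ is
\[
\int\Big(\frac1{4\pi}|\nabla\phi|^2+\sum_{i=1}^{n-1}\mu_ie^{\gamma\ps{e_i,\phi}}\Big)d^2x,\qquad \mu_i>0,\quad\gamma\in(0,\sqrt2).
\]
The background charge is $Q=q\sum_i\omega_i$, where $q=\gamma+\frac2\gamma$.

One may add a boundary potential. Fateev \cite{Fa} singles out two choices compatible with the higher-spin symmetry: the boundary cosmological constants all vanish, or they all take one special value. We study the first choice, the Neumann boundary condition.

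Few structure constants are known, even in physics. On the sphere there is the Fateev--Litvinov formula \cite{FL}. With a boundary there are predictions for reflection amplitudes \cite{Fa,AKR} and for one-point functions \cite{FR}.

\subsubsection{The probabilistic approach and our main result}
Toda theories were constructed in \cite{CRV} on the sphere and in \cite{CH0} on surfaces with boundary. Cercl\'e \cite{Cer} proved the Fateev--Litvinov formula for $\sln_3$ and $\gamma\geq1$. Cercl\'e and Huguenin \cite{CH1,CH2} then studied Ward identities and BPZ equations in the $\sln_3$ boundary theory. The first application they propose is an exact formula for $\ps{V_\alpha V_\beta}$, with $V_\alpha$ a generic bulk field and $V_\beta$ a semi-degenerate boundary field. They point out that no such formula has been predicted. We find and prove it, in every rank, for the Neumann condition.

Let $X$ be the $\mathfrak a$-valued Gaussian Free Field (GFF) on the unit disk $\D$ with covariance kernel $G_\D(x,y)=-\ln|x-y|-\ln|1-x\bar y|$. Its circle averages $X_\rho$ define the Gaussian Multiplicative Chaos measures $M_i(dx)=\lim_{\rho\to0}\rho^{\gamma^2}e^{\gamma\ps{e_i,X_\rho(x)}}d^2x$. The structure constant $\ps{V_\alpha(0)V_\beta(1)}$ is
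\begin{equation}\label{eq:U}
U(\alpha,\beta)=\prod_{i=1}^{n-1}\frac{\Gamma(s_i)}{\mu_i^{s_i}}\ \E\Big[\prod_{i=1}^{n-1}Z_i^{-s_i}\Big],\qquad
Z_i=\int_\D\frac{M_i(dx)}{|x|^{\gamma\ps{\alpha,e_i}}|1-x|^{\gamma\ps{\beta,e_i}}},
\end{equation}
where $\gamma s_i=\ps{\alpha+\frac\beta2-Q,\omega_i}$. It is defined under the Seiberg bounds: for all $i$, the numbers $s_i$, $\ps{Q-\alpha,e_i}$ and $\ps{Q-\beta,e_i}$ are positive.

Let $\Gamma_2(x|a,b)$ be the Barnes double Gamma function and $l(x)=\Gamma(x)/\Gamma(1-x)$. Set $\Lambda=\pi\gamma^2\,l(\gamma^2/2)\,(\gamma/2)^{-\gamma^2}$ and
\[
\Upsilon(x)=\frac1{\Gamma_2(x|\gamma,\frac2\gamma)\,\Gamma_2(q-x|\gamma,\frac2\gamma)},\qquad
\Theta(x)=\frac1{\Gamma_2(2x|2\gamma,\frac2\gamma)\,\Gamma_2(q-2x|2\gamma,\frac2\gamma)}.
\]

\begin{theorem}\label{thm:main}
Let $n\geq2$, $\gamma\in(0,\sqrt2)$ and $1\leq k\leq n$. For $\alpha\in\mathfrak a$ and $\kappa\in\R$ set
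\[
\beta=(q-\kappa)\,\omega_{k-1}+\kappa\,\omega_k,\qquad u_j=\ps{Q-\alpha,h_j}+\frac{(k-1)q+\kappa}{2n}.
\]
Whenever $(\alpha,\beta)$ satisfies the Seiberg bounds,
\begin{equation}\label{eq:main}
U(\alpha,\beta)=\big(\gamma\Theta'(0)\big)^{n-1}\prod_{i=1}^{n-1}(\mu_i\Lambda)^{-s_i}\ \frac{\Theta(\kappa/2)}{\prod_{j=1}^n\Theta(u_j)}\ \prod_{1\leq i<j\leq n}\frac{\Upsilon(u_i-u_j)}{\Upsilon(u_i+u_j)}.
\end{equation}
\end{theorem}

The cases $k=1$ and $k=n$ are the usual semi-degenerate weights, proportional to $\omega_1$ or $\omega_{n-1}$. The other values of $k$ give their images under the Weyl group centered at $Q$. The denominator of \eqref{eq:main} has the pattern of the archimedean Asai factor of $GL_n(\C)$ \cite{BP}, with double Gamma functions in place of Gamma functions.

We also obtain the boundary reflection coefficient. It does not depend on $n$, as predicted in \cite{Fa,AKR}.

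\begin{theorem}\label{thm:refl}
Consider any correlation function containing a boundary field $V_\beta$, and put $p=\ps{Q-\beta,e_i}$. Near weights at which $p=0$ and all the other Seiberg bounds hold, it extends meromorphically, and the extension satisfies
\[
V_\beta=(\mu_i\Lambda)^{\frac p{2\gamma}}\frac{\Theta(p/2)}{\Theta(-p/2)}\,V_{\beta+pe_i}.
\]
\end{theorem}

\subsection{Method of proof}

\subsubsection{From a degenerate field to a first shift equation}
Let $F_n(u)$ be the ratio of the two sides of \eqref{eq:main}. Following Teschner \cite{Tes} and its probabilistic versions \cite{KRV,Cer}, we look for two incommensurable periods of $F_n$.

As in \cite{FR}, we insert the degenerate field $V_{-\gamma\omega_1}$ in the bulk. The resulting correlation function solves a hypergeometric equation of order $n$, in which $z\partial_z$ is replaced by a Dunkl--Cherednik operator \cite{Ch}. Related equations for Macdonald's hypergeometric series appear in \cite{CS,Liu}. We derive ours by integration by parts in the manner of Aomoto \cite{Ao}, using the chain kernels of Schechtman--Varchenko \cite{SV}. Together with the Neumann condition and a reflection principle, the equation shows that $F_n$ is invariant under $u\mapsto u+\gamma(\epsilon_i-\epsilon_j)$.

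\subsubsection{From higher rank to a second shift equation}
The second period would normally come from the field $V_{-\frac2\gamma\omega_1}$. Inserting it in the bulk always violates the Seiberg bounds here. An obstruction of the same kind explains the restriction $\gamma\geq1$ in \cite{Cer} and the use of conformal welding in \cite{ARS}.

We vary $n$ instead. If $s_n=0$, the $\sln_{n+2}$ moment factors into an $\sln_n$ moment and a Liouville one-point function. This relates $F_{n+2}(u,x,-x)$ to $F_n(u)$. The automorphism of the Dynkin diagram then relates $F_{n+2}(u,x,q-x)$ to $F_n(u)$. Both relations apply when three of the coordinates are $u_1$, $-u_1$ and $u_1+q$. Comparing them gives the period $q$.

The only exact formulas we use are those of \cite{KRV,ARS}. We do not use the Ward identities or differential equations of \cite{CH1,CH2}, and we make no claim about non-zero boundary cosmological constants.

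\section{The general framework and some technical estimates}

\subsection{The general framework}
Throughout, $g=\gamma^2/2\in(0,1)$ and $\bar u=u_1+\dots+u_n$.

\subsubsection{Correlation functions}
Consider insertions at points $z_m$, with charges $\mathsf a_m=\alpha_m$ in the bulk and $\mathsf a_m=\beta_m/2$ on the boundary. Put
\[
h=\sum_m\mathsf a_mG_\D(\cdot,z_m),\qquad Z_i=\int_\D e^{\gamma\ps{e_i,h}}dM_i,\qquad \gamma s_i=\Big\langle\sum_m\mathsf a_m-Q,\omega_i\Big\rangle.
\]
The correlation function is the product of
\begin{equation}\label{eq:zero}
\int_{\R^{n-1}}e^{\sum s_ic_i}\,\E\big[e^{-\sum\mu_ie^{c_i}Z_i}\big]dc=\prod_i\frac{\Gamma(s_i)}{\mu_i^{s_i}}\ \E\Big[\prod_iZ_i^{-s_i}\Big]
\end{equation}
and of the Coulomb factor $\prod_{m<m'}e^{\ps{\mathsf a_m,\mathsf a_{m'}}G_\D(z_m,z_{m'})}\prod_{z_m\in\D}(1-|z_m|^2)^{-|\alpha_m|^2/2}$. This is the definition of \cite{CH0} for the flat disk, up to the normalization of $dc$.

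We freely use Girsanov's theorem and the covariance of this definition under M\"obius maps and conformal changes of metric \cite{HRV,CH0}. We also use that the chaos mass of a ball has negative moments of all orders, uniformly in the regularization \cite{RV}.

For the weights of Theorem~\ref{thm:main}, $\gamma s_i$ equals $\sum_{j\leq i}(\frac q2-u_j)$ if $i<k$, and $\sum_{j>i}u_j$ if $i\geq k$. The Seiberg bounds therefore read
\begin{equation}\label{eq:seiberg}
\tfrac q2>u_1>\dots>u_n>0,\qquad \kappa=2\bar u-(k-1)q\in(0,q).
\end{equation}
Thus $u$ determines $(\alpha,k,\kappa)$, and we write $U(u)$ for $U(\alpha,\beta)$.

\subsubsection{Moments near the boundary}
For $\nu\leq1$, a square of side $y$ at distance of order $y$ from $\partial\D$ has mass with $\nu$-th moment $O(y^\xi)$, where
\[
\xi=(2+2g)\nu-4g\nu^2=1+(2\nu-1)(1-2g\nu).
\]
We fix $\nu<\min(1,\frac1{2g})$, close enough to this bound that
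\begin{equation}\label{eq:nu}
\nu>\tfrac12,\qquad 1<\xi<2,\qquad \xi+4g\nu^2>2,\qquad \xi+4g\nu>\max(2,1+2g).
\end{equation}
This is possible because $g<1$. Summing over Whitney squares gives
\begin{equation}\label{eq:whitney}
\E\big[M_i(B(t,r))^\nu\big]\lesssim r^\xi,\qquad t\in\partial\D .
\end{equation}

\subsubsection{Special functions and Liouville theory}
We have $\Upsilon(q-x)=\Upsilon(x)$ and $\Theta(\frac q2-x)=\Theta(x)$. Both functions have a simple zero at $0$, and they are positive on $(0,q)$ and $(0,\frac q2)$ respectively. The relation
\begin{equation}\label{eq:barnes}
\Gamma_2(x|a,b)=(2\pi)^{-\frac12}\,b^{\frac xb-\frac12}\,\Gamma(x/b)\,\Gamma_2(x+a|a,b)
\end{equation}
gives
\begin{equation}\label{eq:shifts}
\frac{\Upsilon(x+\gamma)}{\Upsilon(x)}=\Big(\frac\gamma2\Big)^{1-\gamma x}l\Big(\frac{\gamma x}2\Big),\qquad
\frac{\Theta(x+\gamma)}{\Theta(x)}=\Big(\frac\gamma2\Big)^{1-g-2\gamma x}\frac{\Gamma(\gamma x)}{\Gamma(1-g-\gamma x)}.
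\end{equation}

For $n=2$ the model is Liouville theory with coupling $\sqrt2\gamma$. The DOZZ formula \cite{KRV} states that, under the Seiberg bounds and with $p_m=\ps{Q-\alpha_m,e_1}$, the three-point function of the sphere is a constant multiple of
\begin{equation}\label{eq:DOZZ}
(\mu_1\Lambda)^{\frac{p_1+p_2+p_3-q}{2\gamma}}\ \frac{\Upsilon(p_1)\Upsilon(p_2)\Upsilon(p_3)}{\prod_{\pm,\pm}\Upsilon\big(\frac12(q-p_3\pm p_1\pm p_2)\big)}.
\end{equation}
The FZZ formula \cite[Theorem 1.1 and Section 1.3]{ARS}, moved to the disk, states the following. If $\beta=0$ and $\ps{Q-\alpha,e_1}=2x$ with $0<x<\gamma/2$, then
\[
\E[Z_1^{x/\gamma}]=2\sqrt\pi\,\Big(\frac{\pi l(g)}4\Big)^{x/\gamma}\frac{\Gamma(1-\gamma x)}{\Gamma(\frac12+\frac x\gamma)}.
\]
This can be rewritten as
\begin{equation}\label{eq:FZZ}
\Gamma(-x/\gamma)\,\E[Z_1^{x/\gamma}]=\Lambda^{x/\gamma}\,\frac{\gamma\,\Theta'(0)^2\,\Upsilon(2x)}{\Upsilon'(0)\,\Theta(x)\Theta(-x)}.
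\end{equation}
Indeed, the two sides are proportional by \eqref{eq:barnes} and the identity $\Gamma_2(y|\gamma,\frac2\gamma)=\Gamma_2(y|2\gamma,\frac2\gamma)\Gamma_2(y+\gamma|2\gamma,\frac2\gamma)$. Both are equivalent to $-2\gamma/x$ at $0$.

\subsection{Analyticity and reflection}
In this subsection we work in the half-plane. We choose coordinates in which the unit disks (or half-disks) around the insertions are far apart, and a metric that is Euclidean on them. We write $\alpha_m$ for bulk and boundary weights alike, and set $\tau_m=1$ in the bulk and $\tau_m=2$ on the boundary.

Let $\Phi$ be the field, including the zero mode and the drift due to the insertions. Then
\[
\Phi(z_m+e^{-t+i\theta})-Qt=x_t^m+\varphi^m_t(\theta).
\]
Here $x^m$ is a Brownian motion with variance $\tau_m$ and drift $\alpha_m-Q$. The function $\varphi_t^m$ has mean zero, and its Fourier modes are Ornstein--Uhlenbeck processes with rates $1,2,\dots$ The driving noises are independent of each other and of the field outside the disks.

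Let $Z_{i,t}$ be the part of $Z_i$ outside the disks of radius $e^{-t}$. For $\sigma\leq\frac12$, the annulus $[t,t+1]$ around $z_m$ contributes to $Z_i$ a mass whose $\sigma$-th moment is
\begin{equation}\label{eq:annulus}
O\big(\exp(-t\gamma\sigma\ps{Q-\alpha_m,e_i}+t\tau_m\gamma^2\sigma^2)\big).
\end{equation}
For functionals of the field outside these small disks, replacing each $\alpha_m$ by $\alpha_m+\delta_m$ amounts to inserting
\[
\mathcal E_t=\prod_m\exp\Big(\frac1{\tau_m}\ps{\delta_m,x^m_t-(\alpha_m-Q)t}-\frac t{2\tau_m}\ps{\delta_m,\delta_m}\Big).
\]

\begin{lemma}\label{lem:ana}
The moment in \eqref{eq:U} is analytic in $(\alpha,\beta)$ near any point where $\ps{Q-\alpha,e_i}>0$, $\ps{Q-\beta,e_i}>0$ and $s_i\geq0$ for all $i$. If $\ps{\beta,e_{n-1}}=0$, the condition on $s_{n-1}$ can be relaxed to $-s_{n-1}<\min(\frac12,\frac1\gamma\ps{Q-\alpha,e_{n-1}})$.
\end{lemma}
\begin{proof}
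We follow \cite{KRV}. Up to an explicit analytic factor, the moment at the weights $\alpha_m+\delta_m$ is the limit of $\E[\mathcal E_t\prod Z_{i,t}^{-s_i}]$, taken at $c=0$. This is an entire function of $\delta$. Between $t$ and $t+1$ the product changes by at most
\[
C\prod_i\big(Z_{i,0}^{-\Re s_i}+Z_i^{-\Re s_i}\big)\sum_i\min\Big(1,\frac{Z_{i,t+1}-Z_{i,t}}{Z_{i,0}}\Big).
\]
By \eqref{eq:whitney} and \eqref{eq:annulus}, for small $\delta$ the first product is bounded in some $L^r$ with $r>1$. The sum decays exponentially in every $L^{r'}$, $r'<\infty$. Since $\mathcal E_t$ is a martingale, H\"older's inequality bounds the increments by $Ce^{(C|\delta|^2-b)t}$ with $b>0$. The convergence is thus uniform for small complex $\delta$.
\end{proof}

We now cross a wall of the Weyl chamber. Reflection relations for bulk fields were obtained by other methods in \cite{KRV,GKRV}, and for $\sln_3$ in \cite{Cer}.

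\begin{proposition}\label{prop:refl}
Fix a simple root $e_i$ and an insertion with weight $\alpha_1$, and put $p=\ps{Q-\alpha_1,e_i}$. Consider weights at which $p=0$ and all the other Seiberg bounds hold. For nearby weights with $p>0$, the correlation function equals $N(p)\mathcal A$, where $\mathcal A$ is holomorphic near the given weights and invariant under $\alpha_1\mapsto\alpha_1+pe_i$.

The function $N$ depends only on $\gamma$, $\mu_i$ and $\tau_1$. The statement also holds on the sphere, with the same $N$. If there is a further bulk insertion of fixed weight $-\gamma\omega_1$, then $\mathcal A$ is bounded locally uniformly in its position.
\end{proposition}
\begin{proof}
\emph{A rank-one eigenfunction.} Write $\tau=\tau_1$, $y_t=\ps{e_i,x^1_t}$ and $\varphi_t=\ps{e_i,\varphi_t^1}$. At the given weights $y$ is a driftless Brownian motion of variance $2\tau$. Let $\mathbb P$ be the stationary law of $\varphi$, and let $T_0$ be the time-one transition operator of $(y,\varphi)$. Let $T$ be the same operator weighted by $e^{-\mu_iZ}$, where $Z$ is the $i$-th mass of the annulus $[0,1]$. Both act on $\mathcal H_\eps=L^2(e^{-2\eps|y|}dy\otimes\mathbb P)$, with $\eps>0$ small. We claim that $T-1$ is onto, with a one-dimensional kernel.

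The operator $T_0$ is the tensor product of a heat kernel and a Hilbert--Schmidt operator with eigenvalues $e^{-j}$, $j\geq0$, the eigenvalue $1$ being simple. The kernel of $T$ is that of $T_0$ times a factor in $[0,1]$. This factor tends to $1$ when both endpoints are translated to $y=-\infty$, and to $0$ when they are translated to $y=+\infty$.

Cut $\R$ into unit intervals. The $(m,m')$ block of $T-1_{y<0}T_01_{y<0}$ has Hilbert--Schmidt norm $O(e^{-b(m-m')^2})$. By dominated convergence, this norm tends to $0$ as $|m|\to\infty$ with $m-m'$ fixed. So this difference is compact.

On $y<0$ we are left with Wiener--Hopf operators with symbols $e^{\tau(\eps+i\theta)^2-j}-1$, $\theta\in\R$. Those with $j\geq1$ are uniformly invertible. For $j=0$ the symbol does not vanish and winds once around $0$. By the index theorem for Wiener--Hopf operators, $T-1$ is Fredholm of index $\pm1$.

An element $f$ of the cokernel lies in $L^2(e^{2\eps|y|}dy\otimes\mathbb P)\subset L^2(dy\otimes\mathbb P)$ and satisfies $|f|\leq T_0|f|$. Since $T_0$ strictly decreases the norm of every non-zero element of $L^2$, we get $f=0$. This proves the claim.

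For $\lambda$ near $1$, the kernel of $T-\lambda$ is therefore spanned by a vector $\Psi_\lambda$ that is holomorphic in $\lambda$. Once normalized by a fixed linear form, it does not change when $\eps$ is decreased.

Take $p>0$ small and $\lambda=e^{p^2/4\tau}$. The decreasing limit of $\lambda^{-t}T^te^{-py/2\tau}$ is $e^{-py/2\tau}$ times the Laplace transform of the total mass under the drift $-p$. It is a non-zero element of the kernel, and we define $N(p)$ by writing it as $N(p)\Psi_\lambda$.

\emph{The full theory.} Perturb the weights by $\delta$, with $\delta_1=\delta^\perp-\frac p2e_i$ and $\delta^\perp\perp e_i$. Then $\mathcal E_t=\lambda^{-t}e^{-py_t/2\tau}\mathcal E_t'$, where the increments of the martingale $\mathcal E'$ do not involve $(y,\varphi)$. With $s_j$ and $Z_{j,t}$ computed at the given weights, set
\[
\mathcal A_t=\lambda^{-t}\int e^{\sum s_jc_j}\,\E\Big[\Psi_\lambda(y_t,\varphi_t)\,\mathcal E'_t\,e^{-\sum\mu_je^{c_j}Z_{j,t}}\Big]dc .
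\]
This depends on $p$ only through $\lambda$, so it is even in $p$. For real $\delta$ with $p>0$, monotone convergence shows that $N(p)\mathcal A_t$ tends to the correlation function. It remains to prove uniform convergence for small complex $\delta$.

Since $T\Psi_\lambda=\lambda\Psi_\lambda$, the Markov property gives
\[
|\mathcal A_{t+1}-\mathcal A_t|\leq|\lambda|^{-t-1}\int e^{\sum s_jc_j}\,\E\Big[|\Psi_\lambda(y_{t+1},\varphi_{t+1})|\,|\mathcal E'_{t+1}|\,e^{-\sum\mu_je^{c_j}Z_{j,0}}\min(1,R_t)\Big]dc.
\]
Here $R_t$ is the potential of all the annuli $[t,t+1]$, except for the $i$-th term around $z_1$. We apply H\"older's inequality with exponents $\frac32,9,9,9$. The last three factors have norms at most
\[
Ce^{C|\delta||c|+C|\delta|^2t},\qquad C_K\prod_j\min(1,e^{-Kc_j}),\qquad Ce^{-bt}\Big(1+\sum_je^{c_j}\Big).
\]
The exponent $K$ is arbitrary, and $b>0$ comes from \eqref{eq:annulus} and does not depend on $\eps$.

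For the first factor, note that $y_t-y_0$ is independent of $(y_0,\varphi_t)$, with density at most $Ce^{C\eps^2t-2\eps|y|}$. Moreover $\varphi_t$ is a sample of $\mathbb P$ plus the trace of an independent Gaussian harmonic function, of size $O(e^{-t})$. For large $t$ its law thus has a density bounded in $L^8(\mathbb P)$. The first norm is therefore at most $Ce^{C\eps|c|+C\eps^2t}\|\Psi_\lambda\|_{\mathcal H_\eps}$.

All the $s_j$ are positive. So for $\eps$ small, and then $|\delta|$ small, the integrals converge and the increments decay exponentially. The bounds are locally uniform in the position of a further insertion $-\gamma\omega_1$, around which no disk needs to be removed.
\end{proof}

Apply the proposition to \eqref{eq:DOZZ}, whose denominator is even in $p_1$. For a bulk insertion we find
\begin{equation}\label{eq:Nbulk}
N(p)=(\mu_i\Lambda)^{\frac p{2\gamma}}\,\Upsilon(p)\times\big(\text{an even meromorphic function of }p\big).
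\end{equation}

\subsection{Some technical estimates}\label{sub:est}

\subsubsection{The degenerate insertion}
Until the end of Subsection~\ref{sub:first} we study $\ps{V_{-\gamma\omega_1}(z)V_\alpha(0)V_{\kappa\omega_1}(1)}$. We use the parameters
\begin{equation}\label{eq:param}
u_j=\ps{Q-\alpha,h_j}+\frac{\kappa-2\gamma}{2n},\qquad a_j=\frac{1-\gamma u_j}2,\qquad\hat\kappa=\frac{\gamma\kappa}2=\gamma\bar u+2g .
\end{equation}
Then $\gamma s_i=\sum_{j>i}u_j$. We assume the Seiberg bounds, which are $u_1>\dots>u_n>0$ and $\bar u+\gamma<\frac q2$. They can be met because $\gamma<\sqrt2$.

Let $G(z)$ be the corresponding quantity \eqref{eq:zero}. It depends on $z$ only through a factor $|x-z|^{2g}|1-x\bar z|^{2g}$ in $Z_1$, so it is defined and continuous on $\C$. With $z^*=1/\bar z$,
\begin{equation}\label{eq:G0}
G(0)=U(u+\gamma\epsilon_1),\qquad G(z^*)=|z|^{4gs_1}G(z).
\end{equation}

Let $\mathcal N_j$ be the measure $-\mu_je^{c_j}e^{\gamma\ps{e_j,h}}M_j$, extended to the Riemann sphere by the reflection $x\mapsto x^*$. Let $f$ be a function of variables $(x_j)_{j\in J}$, with $J\subset\{1,\dots,n-1\}$. We call $j$ the \emph{type} of $x_j$ and set
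\[
\br f=\int e^{\sum s_ic_i}\,\E\Big[e^{-\sum\mu_ie^{c_i}Z_i}\int f\prod_{j\in J}\mathcal N_j(dx_j)\Big]dc .
\]
The measure defining $\br{\cdot}$ transforms like $G$ under $z\mapsto z^*$.

To regularize, we pass to the round metric. This multiplies $\br{\cdot}$ by a constant times $(1+|z|^2)^{2gs_1}$. We view $\Phi$ as a $*$-invariant field on the sphere and convolve it, drift included, with a rotation-invariant mollifier at scale $\eps$. Below, $z$ stays in a compact subset of $\D\setminus\{0\}$.

\subsubsection{Fusion estimates}
For $x\in\D$ put $\ell_1(x)=\eps+|x||1-x|$, and $\ell_j(x)=\eps+|x|$ for $j\geq2$. Put $y_j(x)=\min(\ell_j(x),\eps+1-|x|)$. With $d=|x-x'|$, and $y_j,\ell_j$ evaluated at $x$, define
\[
\mathfrak m_j(x)=\ell_j^{\zeta-2}\Big(\frac{y_j}{\ell_j}\Big)^{\xi-2},\qquad
\mathfrak r_j(x,x')=\Big(\frac{d+\eps}{d+y_j}\Big)^{2g}\Big(\frac{d+y_j}{d+\ell_j}\Big)^{4g\nu^2}.
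\]

\begin{lemma}\label{lem:fusion}
There is $\zeta\in(0,1)$ such that, uniformly in $\eps\geq0$, the density of $\br{\cdot}$ on $\D^J$ is bounded in absolute value by $C\prod_{j\in J}\mathfrak m_j(x_j)\prod_{j,j+1\in J}\mathfrak r_j(x_j,x_{j+1})$.
\end{lemma}
\begin{proof}
It suffices to treat $\eps>0$. Integrating out $c$, the density is a multiple of
\[
\E\Big[\prod_{j\in J}\eps^{2g}e^{\gamma\ps{e_j,\Phi(x_j)}}Z_j^{-1}\prod_iZ_i^{-s_i}\Big].
\]
For $r\in\{y_j,\ell_j,1\}$ choose a ball $B_j^r$ of radius $\asymp r$ within distance $O(r)$ of $x_j$. We take it at distance $\gtrsim r$ from $\partial\D$, $0$, $z$ and all the $x_i$. For a small $\eta>0$ we use
\[
Z_j^{-1}\leq Z_j(B_j^{y_j})^{-(1-\nu)}\,Z_j(B_j^{\ell_j})^{-(\nu-\eta)}\,Z_j(B_j^1)^{-\eta}.
\]
We also bound $Z_i^{-s_i}$ using a ball of radius $\asymp1$ of the same kind.

Write $Z_j(B)=r^{2+2g}e^{\gamma\ps{e_j,\Phi(B)}}\tilde Z_j(B)$, where $\Phi(B)$ is the average of $\Phi$ on $B$, and remove all the exponentials by Girsanov's theorem. The resulting shift has bounded oscillation on each ball $B$. Indeed the $x_i$ are far from $B$ on its own scale, and so is any much smaller ball of our family. The $\tilde Z_j(B)$ thus keep uniformly bounded negative moments, and the density is at most
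\[
C\prod_j\eps^{2g}\,y_j^{-(1-\nu)(2+2g)}\,\ell_j^{-(\nu-\eta)(2+2g)}\ \E\big[e^{\gamma\sum_j\ps{e_j,L_j}}\big].
\]
Here $L_j=\Phi(x_j)-(1-\nu)\Phi(B_j^{y_j})-(\nu-\eta)\Phi(B_j^{\ell_j})$.

Let $\chi_j(\rho)$ equal $1$, $\nu$ and $\eta$ on $(0,y_j)$, $(y_j,\ell_j)$ and $(\ell_j,\infty)$ respectively. Up to $O(1)$, the scalar covariance of $L_j$ and $L_{j'}$ is
\[
\int_{|x_j-x_{j'}|+\eps}^1\chi_j(\rho)\chi_{j'}(\rho)\big(1+1_{\rho>1-|x_j|}\big)\frac{d\rho}\rho .
\]
Since $\ps{e_j,e_{j+1}}=-1$, the cross terms contribute at most $C\prod\mathfrak r_j$. The variance of $L_j$ contributes at most $C(y_j/\eps)^{2g}(\ell_j/y_j)^{4g\nu^2}\ell_j^{-4g\eta^2}$. Its mean contributes at most $C\ell_j^{-\gamma\eta(q-b)}$, with $b>0$ by the Seiberg bounds. The total power of $y_j$ is $\xi-2$, and that of $\ell_j$ is $-\xi+\gamma\eta b-4g\eta^2$. We conclude by taking $\eta$ small.
\end{proof}

The drift of $\Phi(x_1)$ gives an additional factor $(|x_1-z|+\eps)^{2g}$ in this bound, which we will use as well.

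Our kernels will be built from $r(x,x')=x/(x-x')$. Put $\varrho=1+|r|$. Up to constants, $\varrho$ is symmetric and invariant under reflecting both points, and $\varrho(x,x'^*)\lesssim\varrho(x,x')$ on $\D^2$. So in estimates we may assume that all points lie in $\D$. Each $\mathfrak m_j$ is dominated by its value at $\eps=0$, which is integrable. For $\eps=0$, $j\geq2$ and $0\leq\delta<\xi-1$ we have, uniformly in $a\in\D$,
\begin{align}
\int_\D\mathfrak m_j(x)\,\varrho(a,x)^{1+\delta}\,d^2x&\lesssim1,\label{eq:S1}\\
\int_\D\mathfrak m_j(x)\,\varrho(a,x)^2\,\mathfrak r_i(a,x)\,d^2x&\lesssim\begin{cases}1&\text{if }i\geq2,\\|1-a|^{-1}&\text{if }i=1.\end{cases}\label{eq:S2}
\end{align}
Near $0$ these bounds follow by scaling. Near $\partial\D$, the points at distance $\asymp d$ from $a$ have $\mathfrak m_j$-mass $O(d^\xi)$, which gives \eqref{eq:S1}. In \eqref{eq:S2}, write $y=y_i(a)$ and $\ell=\ell_i(a)$. The dyadic scales $d\geq y$ contribute $d^{\xi-2}\min(1,d/\ell)^{4g\nu^2}$ each. The smaller scales contribute in total a constant times the term $d=y$. By \eqref{eq:nu} the sum is $O(\ell^{\xi-2})$.

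\subsubsection{Behavior at the boundary}
The next lemma is the form in which the Neumann condition will select a solution of our differential equation.

\begin{lemma}\label{lem:bdry}
Let $t\in\partial\D\setminus\{1\}$. There is an analytic curve $y\mapsto z(y)$ entering $\D$ transversally at $t$ along which $G$ is a polynomial in $y$ up to $o(y^{1+2g})$.
\end{lemma}
\begin{proof}
Map $\D$ to the half-plane with $t\mapsto0$, and take $z=iy$. Up to an analytic factor, $G=\E[Z(y)^{-s}\Pi]$, where
\[
s=s_1,\qquad\Pi=\prod_{i\geq2}Z_i^{-s_i},\qquad Z(y)=\int|x^2+y^2|^{2g}\,\mathsf M(dx).
\]
Near $0$, the measure $\mathsf M$ has a bounded density with respect to $M_1$.

For dyadic $r$, let $m_r$ be the contribution of $\{|x|\asymp r\}$ to $Z(0)$, the last scale being $|x|\gtrsim1$. Let $I_r=r^{4g}\mathsf M(B(0,2r))$, and let $Z_*$ be the mass of a fixed ball away from $0$. By \eqref{eq:whitney}, \eqref{eq:nu} and H\"older's inequality, there is $\theta$ with $\max(2,1+2g)<\theta<4$ such that
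\begin{equation}\label{eq:theta}
\E\big[\Pi Z_*^{-s}\min(1,I_r/Z_*)\big]\lesssim r^\theta .
\end{equation}
So we may restrict both $Z(y)$ and $Z(0)$ to $|x|>2y$, at a cost $O(y^\theta)$.

Let $Z'$ be the restriction of $Z(0)$. That of $Z(y)$ is $Z'(1+\Delta)$, where $1+\Delta\asymp1$ and
\[
\Delta=\frac{2gy^2}{Z'}\int_{|x|>2y}\Re(x^{-2})|x|^{4g}\,\mathsf M(dx)+O(R),\qquad R=\sum_{r\geq y}\frac{y^4}{r^4}\frac{m_r}{Z'} .
\]
Jensen's inequality gives $\Delta^2\lesssim R$. By \eqref{eq:theta}, $R$ contributes $O(y^\theta)$ to $G$.

In the term linear in $\Delta$ we replace $Z'$ by $Z(0)$, which costs $O(y^\theta)$ by \eqref{eq:theta}. We then extend the integral to all $x$, which costs $y^2\sum_{r\leq y}r^{\theta-2}=O(y^\theta)$. Hence $\E[Z(y)^{-s}\Pi]=C_0+C_2y^2+O(y^\theta)$.
\end{proof}

\section{A BPZ-type differential equation}

\subsection{Gaussian integration by parts}
Write $w=z^*$. We use the notation of a Coulomb gas with sets $X_i$ of charges of type $i$. Inside $\br{\cdot}$, the sum $\sum_{x'\in X_i}F(x')$ stands for $\int F\,d\mathcal N_i$, to which we add $F(x_i)+F(x_i^*)$ if $x_i$ is one of the variables. The sum over $X_i\setminus x_i$ omits the term $F(x_i)$. We also set $X_0=\{z,w\}$ and $X_n=\emptyset$.

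Integration by parts in $c_i$ shows that $\sum_{x'\in X_i}1$ may be replaced by $N_i=-2s_i$. With the conventions $N_n=0$ and $gN_0=2g-\hat\kappa$, we have
\begin{equation}\label{eq:N}
g(N_{l-1}-N_l)=2a_l-1,\qquad 1\leq l\leq n.
\end{equation}

The measure on pairs $(x_j,x')$ with $x'\in X_j\setminus x_j$ is symmetric. Terms containing $r(x_j,x')$ for such a pair are always understood after symmetrization in $x_j$ and $x'$. Set
\[
\mathcal S_j=a_{j+1}-a_j-g+g\!\!\sum_{x'\in X_{j-1}\cup X_{j+1}}\!\!r(x_j,x')-2g\!\sum_{x'\in X_j\setminus x_j}\!r(x_j,x')-\delta_{j1}\hat\kappa\,r(x_1,1).
\]

\begin{lemma}\label{lem:IBP}
Let $f$ be smooth in $z$ and in the variables $x_j$ on the sphere. As distributions in $z\notin\partial\D\cup\{0\}$,
\[
z\partial_z\br f=\br{z\partial_zf+gf\textstyle\sum_{x'\in X_1}r(z,x')},\qquad \br{x_j\partial_{x_j}f+f\mathcal S_j}=0.
\]
For $j=1$, the second identity requires that $f$ vanish at $x_1=1$.
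\end{lemma}
\begin{proof}
We use the regularization of Subsection~\ref{sub:est}. The covariance is $C_\eps(x,x')+C_\eps(x,x'^*)$, where
\[
x\partial_xC_\eps(x,x')=-\tfrac12\theta_\eps(x,x')\big(r(x,x')-b(x)\big),\qquad b(x)=\frac{|x|^2}{1+|x|^2}.
\]
The function $\theta_\eps$ is symmetric, bounded, and equal to $1$ at distances larger than $C\eps$. The drift is that of the charges $\alpha,\alpha,\kappa\omega_1,-\gamma\omega_1,-\gamma\omega_1$ placed at $0,\infty,1,z,w$. Differentiating it in $z$ gives the first identity, because the term in $b(z)$ cancels the derivative of $(1+|z|^2)^{2gs_1}$.

Next, Stokes' formula on the sphere gives
\[
\br{x_j\partial_{x_j}f+f\big(1-2b(x_j)+\gamma\ps{e_j,x_j\partial\Phi(x_j)}\big)}=0.
\]
Gaussian integration by parts replaces $\gamma\ps{e_j,x_j\partial\Phi(x_j)}$ by
\[
-\frac\gamma2\sum_{x'}\ps{e_j,\mathsf a(x')}\,\theta_\eps(x_j,x')\big(r(x_j,x')-b(x_j)\big).
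\]
The sum runs over the five charges above and over the $X_i\setminus x_j$, $i\geq1$, for which $\mathsf a(x')=\gamma e_i$. These charges add up to $2Q-\gamma e_j$. Once $\theta_\eps$ is replaced by $1$, the coefficient of $b(x_j)$ is therefore $-2+\gamma q-\gamma^2=0$. The constant term is $1-\frac\gamma2\ps{\alpha,e_j}=a_{j+1}-a_j-g$.

It remains to justify the limit $\eps\to0$. The regularized measures converge weakly in probability to measures without atoms and without mass on $\partial\D$. So it suffices to check uniform integrability.

For two points of the same type, the symmetrized kernel is
\begin{equation}\label{eq:sym}
f(x)r(x,x')+f(x')r(x',x)=f(x')+r(x,x')\big(f(x)-f(x')\big),
\end{equation}
which is bounded. So is $f\,r(x_1,1)$. Bounded kernels are controlled by the factor $e^{-\sum\mu_ie^{c_i}Z_i}$. The other kernels are $O(\varrho(x,x'))$ for two points of adjacent types. After integrating out all the other variables, Lemma~\ref{lem:fusion} and \eqref{eq:S1} show that they are bounded in $L^{1+\delta}$.
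\end{proof}

\subsection{Chains of screening charges}
We need three algebraic identities. The first is $r(x,x')+r(x',x)=1$, and the others are
\begin{align}
r(a,x)r(x,c)&=r(a,c)\big(r(a,x)-r(c,x)\big),\label{eq:I1}\\
r(a,x)r(x,x')+r(a,x')r(x',x)&=r(a,x)r(a,x').\notag
\end{align}
Write $\equiv$ for equality after symmetrization in $x,x'$. The three identities imply
\begin{equation}\label{eq:serre}
\begin{aligned}
r(a,x)r(x,c)\,\big[r(a,x')-2r(x,x')+r(c,x')\big]&\equiv0,\\
r(a,x)\,\big[r(a,x')-2r(x,x')\big]&\equiv0,\\
r(x,c)\,\big[-2r(x,x')+r(c,x')\big]&\equiv-r(x,c),\\
-2r(x,x')&\equiv-1.
\end{aligned}
\end{equation}

For $1\leq l\leq m\leq n-1$ let $K_{l,m}=g^{m-l+1}\prod_{j=l}^{m-1}r(x_j,x_{j+1})$, a function of $x_l,\dots,x_m$. Set
\[
D_{l,m}=\br{K_{l,m}},\qquad J_m=\br{r(z,x_1)K_{1,m}},\qquad J_m^*=\br{r(w,x_1)K_{1,m}}.
\]
We use the conventions $D_{l,l-1}=J_0=J_0^*=G$ and $D_{l,n}=J_n=0$.

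\begin{lemma}\label{lem:chain}
These integrals converge absolutely. For $2\leq l\leq m+1\leq n$,
\begin{equation}\label{eq:D}
D_{l-1,m}=D_{l,m+1}+(a_{m+1}+a_l-1)D_{l,m}.
\end{equation}
Define $D_{0,m}$ by the same relation with $l=1$. Then, for $0\leq m\leq n-1$,
\begin{equation}\label{eq:J}
\begin{split}
z\partial_zJ_m={}&(a_{m+1}-a_1)J_m+J_{m+1}+g\,r(z,w)(J_m-J_m^*)\\
&+r(z,1)\big[(g-\hat\kappa)J_m+gJ_m^*-D_{0,m}\big].
\end{split}
\end{equation}
\end{lemma}
\begin{proof}
\emph{The algebra.} We first apply Lemma~\ref{lem:IBP} as if the kernels were smooth. The case $m=l-1$ of \eqref{eq:D} is \eqref{eq:N}. The case $m=0$ of \eqref{eq:J} reduces to $z\partial_zG=J_1$, again by \eqref{eq:N}.

For \eqref{eq:D}, take $f=K_{l,m}$ and sum the second identity over $l\leq j\leq m$. The derivatives cancel because $f$ is invariant under dilations. The remaining terms are as follows.
\begin{itemize}
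\item The constants and the interactions between consecutive $x_j$ give $(a_{m+1}-a_l-g)D_{l,m}$.
\item By \eqref{eq:serre}, the other charges of types $l+1,\dots,m$ give $0$, and those of type $l$ give $-g(N_l-1)D_{l,m}$.
\item Type $m+1$ gives $D_{l,m+1}$, and type $l-1$ gives $gN_{l-1}D_{l,m}-D_{l-1,m}$.
\end{itemize}
With \eqref{eq:N}, this is \eqref{eq:D}.

For \eqref{eq:J}, apply the first identity to $r(z,x_1)K_{1,m}$. Add the second identity, for $1\leq j\leq m$, applied to $f_1(x_1)K_{1,m}$, where $f_1(x)=r(z,x)-r(z,1)$. The derivatives cancel again. Set aside the term in $\hat\kappa$. By \eqref{eq:serre} and \eqref{eq:I1}, the part containing $r(z,x_1)$ gives the first line of \eqref{eq:J}. The part containing $r(z,1)$ is computed as for \eqref{eq:D}, and equals
\[
-r(z,1)\big[(a_{m+1}-a_1+2g-gN_1)D_{1,m}+D_{1,m+1}-gJ_m-gJ_m^*\big].
\]
Finally $f_1(x)r(x,1)=r(z,1)(r(z,x)-1)$, so the term in $\hat\kappa$ is $-\hat\kappa\,r(z,1)(J_m-D_{1,m})$. Summing and using \eqref{eq:N} with $l=1$ gives \eqref{eq:J}.

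\emph{Cut-offs.} To justify this, multiply $r(z,x_1)$ and each $r(x_j,x_{j+1})$ by $\chi(d/\delta)$. Here $d$ is the chordal distance between the two points, and $\chi$ is smooth, zero near $0$ and equal to $1$ on $[1,\infty)$. Lemma~\ref{lem:IBP} now applies. The derivative of a cut-off along dilations is bounded and tends to $0$ pointwise as $\delta\to0$.

The cut-off kernel $r_\delta$ satisfies
\begin{equation}\label{eq:cut}
|r(x,x')|\,|r_\delta(a,x)-r_\delta(a,x')|\lesssim\varrho(a,x)\varrho(a,x'),
\end{equation}
and likewise for $r_\delta(\cdot,a)$. Indeed, without cut-off the left side equals $|r(x,a)r(a,x')|$. The two cut-offs differ only if one point, say $x$, is within $\delta$ of $a$. Their difference times $|r(x,x')|$ is then $O(\varrho(a,x))$.

\emph{Dominated convergence.} The interactions between consecutive points of the chain, including $z$ and $x_1$, pair up into constants. So the terms without a second point of the same type are bounded by a product of factors $\varrho$ along a chain. These are integrable by Lemma~\ref{lem:fusion} and \eqref{eq:S1}, integrating the highest type first.

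Each remaining term has a second point $x'$ of the same type $i$ as a chain variable $x$. Let $a$ and $c$ be the neighbors of $x$, of types $i-1$ and $i+1$. Factors involving an absent neighbor are omitted. By \eqref{eq:I1},
\begin{equation}\label{eq:tri}
\varrho(a,x)\varrho(x,c)\lesssim\varrho(a,c)\big(\varrho(a,x)+\varrho(x,c)\big).
\end{equation}

Suppose $i\geq2$. By \eqref{eq:sym} and \eqref{eq:cut}, the factors involving $x$ or $x'$ are bounded, up to exchanging these two points, by
\[
\varrho(a,x)\varrho(x,c)\big(\varrho(a,x')+\varrho(c,x')\big)\lesssim\varrho(a,c)\big(\varsigma(x)+\varsigma(x')\big),
\]
where $\varsigma=\varrho(a,\cdot)^2+\varrho(c,\cdot)^2$. In each of the two terms, one point of type $i$ has disappeared and integrates to a constant. We integrate the other one by \eqref{eq:S2}, noting that $\mathfrak r_i$ is symmetric up to constants. What is left is a chain. If $a=x_1$ we lose a factor $|1-x_1|^{-1}$, which is compensated by $|f_1(x_1)|\lesssim|1-x_1|\varrho(z,x_1)$.

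Suppose $i=1$. The factors are then bounded by $\varrho(z,x)\varrho(x,c)\big(\varrho(z,x')+|1-x|\varrho(c,x')\big)$. We use \eqref{eq:tri} and $|1-x|\varrho(x,c)\lesssim1+|1-c|\varrho(x,c)$ to bound this by $C\varrho(z,c)(\varsigma(x)+\varsigma(x'))$, where now
\[
\varsigma(x)=|1-c|^{-1}\varrho(z,x)^2+|1-c|\,\varrho(c,x)^2 .
\]
The first term is integrable thanks to the factor $|x-z|^{2g}$ and to \eqref{eq:S1}. For the second term, when $c$ is near $z$ we integrate $x$ first, using $\mathfrak r_1\lesssim|x-c|^{2g}$. Otherwise we bound it by $C|1-x|\varrho(c,x)^2+C\varrho(c,x)$ and integrate $c$ first, by \eqref{eq:S2} and \eqref{eq:S1}.
\end{proof}

\subsection{The equation}
Let $\sigma$ exchange $z$ and $w$, so that $\sigma f(z)=f(z^*)$, and put $w\partial_w=\sigma z\partial_z\sigma$. With $r=r(z,w)$, the Dunkl--Cherednik operators are
\[
\T_1=z\partial_z-g\,r\,(1-\sigma)+\tfrac g2,\qquad \T_2=w\partial_w+g\,r\,(1-\sigma)-\tfrac g2 .
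\]
Define $H=SG$, where $S(z)=|z|^{2a_1-g}|1-z|^{2(\hat\kappa-g-1)}$. By \eqref{eq:G0} and \eqref{eq:param}, $\sigma H=H$. The Coulomb factor depends on $\alpha$ only through $|z|^{\gamma\ps{\omega_1,\alpha}}$, and so does $S$. Hence $H$ is the full correlation function times a factor independent of $\alpha$.

\begin{proposition}\label{prop:BPZ}
Outside $\partial\D\cup\{0\}$, in the sense of distributions,
\begin{equation}\label{eq:BPZ}
\prod_{j=1}^n(\T_1-a_j)\,H=\prod_{j=1}^n(\T_1-1+a_j)\,(zH).
\end{equation}
\end{proposition}
\begin{proof}
Put $\pi_m(t)=\prod_{j=m+2}^n(t-a_j)$, so that $(t-1+a_l)\pi_m=\pi_{m-1}+(a_{m+1}+a_l-1)\pi_m$. By \eqref{eq:D} and descending induction on $l$, we have $D_{l,m}=d_{l,m}G$ for constants satisfying
\begin{equation}\label{eq:gen}
\sum_{m=l-1}^{n-1}d_{l,m}\pi_m(t)=\prod_{j=l+1}^n(t-1+a_j),\qquad0\leq l\leq n.
\end{equation}

Set $Y_m=(1-z)SJ_m$. Then $\sigma Y_m=(1-w)SJ_m^*$. We also have
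\begin{gather*}
z\partial_z\ln\big((1-z)S\big)=a_1-\tfrac g2+(\hat\kappa-g)r(z,1),\\
(1-z)\big(r(z,w)-r(z,1)\big)=(1-w)\,r(z,w).
\end{gather*}
So \eqref{eq:J} becomes $Y_{m+1}=(\T_1-a_{m+1})Y_m-d_{0,m}\,zH$. Since $Y_0=H-zH$ and $Y_n=0$, we get $\pi_{-1}(\T_1)H=\sum_{m=-1}^{n-1}d_{0,m}\pi_m(\T_1)(zH)$. We conclude by \eqref{eq:gen} with $l=0$.
\end{proof}

\section{Shift equations and computation of the structure constant}

Both sides of \eqref{eq:main} are proportional to $\prod\mu_i^{-s_i}$, so we take $\mu_i\Lambda=1$ for all $i$. Until further notice $\gamma^2$ is irrational.

\subsection{The connection problem}
Call $a=(a_j)$ \emph{generic} if $1,g,a_1,\dots,a_n$ are linearly independent over $\mathbb Q$. Set
\[
\mathcal K_i(u)=\frac{\Gamma(2a_i-g)}{\Gamma(1-2a_i)}\prod_{j\neq i}l(a_j-a_i)\,l(a_i+a_j).
\]

\begin{proposition}\label{prop:conn}
For generic $a$, we have $H=\sum_iA_i|z|^{2a_i-g}\mathcal F_i$ near $0$, where the $\mathcal F_i$ are power series in $z,\bar z$ with constant term $1$. Moreover
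\[
A_1=U(u+\gamma\epsilon_1),\qquad A_1/\mathcal K_1(u)=A_2/\mathcal K_2(u).
\]
\end{proposition}
\begin{proof}
\emph{A first-order system.} The operators $\T_1$ and $\T_2$ commute, since their sum is the Euler operator. A direct computation gives
\[
\sigma\T_1=\T_2\sigma+g,\qquad\T_1z\sigma=z\sigma(\T_2+1),\qquad\T_2z\sigma=z\sigma\T_1 .
\]
For a polynomial $f(t_1,t_2)$ put $v(f)=f(\T_1,\T_2)H$. Then $\sigma v(f)=v(\hat\sigma f)$, where
\[
\hat\sigma f=f(t_2,t_1)+g\,\frac{f(t_1,t_2)-f(t_2,t_1)}{t_1-t_2}
\]
is an involution. By induction on the degree, $v(f)$ is a differential operator in $z\partial_z$ and $w\partial_w$ applied to $H$. Its coefficients are polynomials in $r$, and at $r=0$ it reduces to $f(z\partial_z+\frac g2,w\partial_w-\frac g2)$.

Let $P(t)=\prod(t-a_j)$ and $P^*(t)=\prod(t+a_j)$. Applying $\T_2^m$ to \eqref{eq:BPZ}, and then $\sigma$, gives
\begin{equation}\label{eq:AB}
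\begin{aligned}
v\big(P(t_1)t_2^m\big)&=z\,v\big(\hat\sigma(t_1^mP^*(t_2))\big),\\
v\big(\hat\sigma(P(t_1)t_2^m)\big)&=w\,v\big(t_1^mP^*(t_2)\big).
\end{aligned}
\end{equation}
Let $\mathcal P$ be the space of polynomials of degree less than $n$ in each variable. It is stable under $\hat\sigma$, and for $m<n$ it contains $\hat\sigma(t_1^mP^*(t_2))-P(t_1)t_2^m$. By \eqref{eq:AB}, the restriction of $v$ to $\mathcal P$ therefore solves
\begin{equation}\label{eq:KZ}
\begin{aligned}
z\partial_zv&=\Big(E_1-\tfrac g2+g\,r\,(1-\hat\sigma)+\frac z{1-z}R_1\Big)v,\\
w\partial_wv&=\Big(E_2+\tfrac g2-g\,r\,(1-\hat\sigma)+\frac1{w-1}R_2\Big)v .
\end{aligned}
\end{equation}
The matrices $E_1,E_2,R_1,R_2$ are polynomial and symmetric in the $a_j$. The first two come from multiplication by $t_1$ modulo $P(t_1)$ and by $t_2$ modulo $P^*(t_2)$. They are diagonalizable, with eigenvalues $a_j$ and $-a_j$ respectively.

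It follows that $v$ is real-analytic on $\D\setminus\{0\}$. We now regard $z$ and $w$ as independent complex variables. Solving the two equations alternately continues $v$ along any path avoiding $z=w$ and $z,w\in\{0,1\}$. We start from $z\in(-1,0)$, $w=1/z$, and continue to a neighborhood of the real region $w<z<0$.

\emph{Expansion at $z=0$.} The Frobenius method for the first equation gives
\[
H=\sum_i(-z)^{a_i-\frac g2}\big((-w)^{\frac g2}\phi_i(w)+O(z)\big).
\]
Take leading terms in the second line of \eqref{eq:AB} with $m=0$. With $\vartheta=w\partial_w$, we obtain the hypergeometric equation
\begin{equation}\label{eq:hyp}
(\vartheta-a_i+g)\prod_{j\neq i}(\vartheta-a_j)\,\phi_i=w\prod_j(\vartheta+a_j)\,\phi_i .
\end{equation}
Its exponents at infinity are the $-a_j$. The coefficients of \eqref{eq:KZ} are holomorphic in $(z,1/w)$ near $(0,0)$. So $H$ is there a sum of terms
\[
A_{ij}(-z)^{a_i-\frac g2}(-w)^{\frac g2-a_j}\big(1+O(z)+O(1/w)\big).
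\]
On $w=1/\bar z$, turning around $0$ multiplies such a term by $e^{2\pi\sqrt{-1}(a_i-a_j)}$. Since $H$ is single-valued, $A_{ij}=A_i\delta_{ij}$. As $a_1$ is the smallest exponent, $A_1=G(0)=U(u+\gamma\epsilon_1)$.

Thus $\phi_i$ is $A_i$ times the Frobenius solution of \eqref{eq:hyp} that behaves like $(-w)^{-a_i}$ at infinity. For $j\neq i$, let $c_{ij}$ be its coefficient of $(-w)^{a_j}$ at $w=0$. Put $\lambda=a_2-a_1$. The Mellin--Barnes connection formula gives
\begin{equation}\label{eq:c12}
c_{12}=A_1\frac{\Gamma(1-\lambda)\Gamma(-\lambda-g)}{\Gamma(1-2a_2)\Gamma(2a_1-g)}\prod_{j\geq3}\frac{\Gamma(1+a_1-a_j)\Gamma(a_j-a_2)}{\Gamma(1-a_2-a_j)\Gamma(a_1+a_j)}.
\end{equation}
The coefficient $c_{21}$ is obtained by exchanging the indices $1$ and $2$.

\emph{The Neumann condition.} The residue of \eqref{eq:KZ} along $z=w$ is $g(1-\hat\sigma)$, with eigenvalues $0$ and $2g\notin\Z$. Near the diagonal we can therefore write
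\[
H=H^{\rm reg}+(z-w)^{2g}H^{\rm sing}
\]
with both functions holomorphic. By Lemma~\ref{lem:bdry}, $H^{\rm sing}$ vanishes to second order on the diagonal along an arc of $\partial\D$ through $-1$. By analytic continuation the same holds at all points $z=w<0$.

Now use the coordinates $(x,w)$, with $x=z/w$. The equation in $x$ has coefficients holomorphic at $w=0$. By \eqref{eq:hyp}, for small $w$ the function $H$ is a sum over $i\leq j$ of terms $(-w)^{a_i+a_j-g\delta_{ij}}$ times a power series in $w$. This holds for small $x$, hence for all $x\in(0,1)$, and it holds separately for the regular and singular parts at $x=1$. The exponents are distinct modulo $\Z$.

Let $H^0$ be the term of this expansion that is homogeneous of degree $a_1+a_2$. Its singular part vanishes to second order at $x=1$. At $x=0$,
\[
H^0=c_{12}(-z)^{a_1-\frac g2}(-w)^{a_2+\frac g2}(1+O(x))+c_{21}(-z)^{a_2-\frac g2}(-w)^{a_1+\frac g2}(1+O(x)).
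\]
The lowest-degree part of \eqref{eq:BPZ} is $P(\T_1)H^0=0$. This is an ordinary differential equation in $x$, with exponents $a_j-\frac g2$ at $0$.

The operator $(\T_1-\T_2)^2$ commutes with $\T_1$ and $\sigma$, and it multiplies both leading terms of $H^0$ by $\lambda^2$. So $((\T_1-\T_2)^2-\lambda^2)H^0$ solves the same equation with zero leading coefficients, and it vanishes. With $w/z=e^{2\rho}$ and $zw$ fixed, this reads
\[
\big(\partial_\rho^2-2g\coth(\rho)\,\partial_\rho+g^2\big)H^0=\lambda^2H^0 .
\]
The exponents at $\rho=0$ are $0$ and $1+2g$, and the second has been excluded. Hence $H^0$ is proportional to ${}_2F_1\big(\frac{\lambda-g}2,\frac{-\lambda-g}2;\frac12-g;-\sinh^2\rho\big)$.

As $\rho\to\infty$, the coefficients of $e^{(g\pm\lambda)\rho}$ in this function are proportional to $\Gamma(\pm\lambda)/\Gamma(\pm\lambda-g)$. Therefore
\[
c_{12}\frac{\Gamma(\lambda-g)}{\Gamma(\lambda)}=c_{21}\frac{\Gamma(-\lambda-g)}{\Gamma(-\lambda)}.
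\]
Insert \eqref{eq:c12} and cancel the factors that are symmetric in $1$ and $2$. This gives $A_1/\mathcal K_1=A_2/\mathcal K_2$.
\end{proof}

\subsection{The first shift equation}\label{sub:first}
For $u$ as in \eqref{eq:seiberg}, let $F_n(u)$ be $U(u)$ divided by the right side of \eqref{eq:main}. Extend $F_n$ to a symmetric function on the cube $\mathcal C_n=(0,\frac q2)^n$.

The diagram automorphism $h_j\mapsto-h_{n+1-j}$ preserves $U$. It sends $(u_j,k,\kappa)$ to $(\frac q2-u_{n+1-j},\,n+1-k,\,q-\kappa)$, so it also preserves the right side of \eqref{eq:main}. Thus
\begin{equation}\label{eq:conj}
F_n(u_1,\dots,u_n)=F_n(\tfrac q2-u_1,\dots,\tfrac q2-u_n).
\end{equation}

We call \emph{walls} the hyperplanes $u_i-u_j\in\gamma\Z$ and $\bar u\in\frac q2\Z$. Off the walls, $F_n$ is positive and analytic by Lemma~\ref{lem:ana}. Near a point lying on exactly one wall, it behaves as follows.
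\begin{enumerate}
\item[(a)] If the wall is of the first kind, $F_n$ is meromorphic. Only the case $u_i=u_j$ needs an argument. There, by Proposition~\ref{prop:refl} and \eqref{eq:Nbulk}, both sides of \eqref{eq:main} are $\Upsilon(p)$ times a meromorphic function even in $p=u_i-u_j$.
\item[(b)] If the wall is $\bar u=kq/2$, put $p=kq-2\bar u$. Then $F_n$ is an analytic function times $N(|p|)/\Theta(|p|/2)$, where $N$ is the boundary function of Proposition~\ref{prop:refl}. Indeed, for $p>0$ the boundary weight is $\beta=p\,\omega_{k-1}+(q-p)\omega_k$, and for $p<0$ it is the reflected weight $\beta+pe_k$.
\end{enumerate}
A convex open set stays connected when the pairwise intersections of walls are removed. So meromorphic identities propagate throughout such a set.

\begin{proposition}\label{prop:shift1}
Let $\mathcal Q_n=\{m\in\Z^n:\sum m_j=0\}$. If $u,u'\in\mathcal C_n$ lie off the walls and $u-u'\in\gamma\mathcal Q_n$, then $F_n(u)=F_n(u')$.
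\end{proposition}
\begin{proof}
Take a point with $u_1=u_2>u_3>\dots>u_n>0$ and $\bar u+\gamma<\frac q2$, otherwise generic. Let $p=u_1-u_2$ vary, with $u_1+u_2$ and the other coordinates fixed.

By Proposition~\ref{prop:refl} and \eqref{eq:Nbulk}, $\tilde H=H/\Upsilon(p)$ extends to an even holomorphic function of $p$ on a punctured disk, locally uniformly in $z$. It solves \eqref{eq:KZ} in the sense of distributions for all these $p$. The value at a point $z_0$ of the associated vector $v$ is holomorphic in $p$. To see this, transport $v$ from $z$ to $z_0$ along the segment using \eqref{eq:KZ}, and average against a test function of $z$.

Let $\tilde A_i(p)$ be the coefficient of $(-z)^{a_i-g/2}(-w)^{g/2-a_i}$ in $\tilde H$. The Frobenius method makes it a linear form in $v(z_0)$, holomorphic in $p$ on a small punctured disk. Changing $p$ to $-p$ preserves $\tilde H$ and exchanges $a_1$ and $a_2$, so $\tilde A_2(p)=\tilde A_1(-p)$.

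The identity $\Upsilon(p)\tilde A_1(p)=U(u+\gamma\epsilon_1)$ holds for generic $p>0$, and its right side is analytic at $p=0$. It therefore holds for $p<0$ as well. Let $\check u$ be $u$ with its first two coordinates exchanged. Proposition~\ref{prop:conn} now gives
\begin{equation}\label{eq:sh}
\frac{U(u+\gamma\epsilon_1)}{\Upsilon(p)\,\mathcal K_1(u)}=\frac{U(\check u+\gamma\epsilon_1)}{\Upsilon(-p)\,\mathcal K_1(\check u)}.
\end{equation}

Let $W(u)=\prod_j\Theta(u_j)^{-1}\prod_{i<j}\Upsilon(u_i-u_j)/\Upsilon(u_i+u_j)$. By \eqref{eq:shifts},
\[
W(u+\gamma\epsilon_1)=(\gamma/2)^{2\gamma\bar u+g-1}\,\mathcal K_1(u)\,W(u).
\]
Also $W(u)/\Upsilon(p)$ is invariant under $u\mapsto\check u$. So $W$ satisfies \eqref{eq:sh} too, and $F_n(u+\gamma\epsilon_1)=F_n(u+\gamma\epsilon_2)$ on an open set.

The ratio of the two sides is meromorphic across walls, because the factor in (b) cancels. Hence the equality holds whenever both points are in $\mathcal C_n$. By symmetry the same is true for any two indices. Finally, $u$ and $u'$ are joined by steps $\gamma(\epsilon_i-\epsilon_j)$ along which each coordinate is monotone, and such a path stays in $\mathcal C_n$.
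\end{proof}

We extend $F_n$ by periodicity to $\mathcal U_n=\mathcal C_n+\gamma\mathcal Q_n$. Its symmetry, \eqref{eq:conj}, (a) and (b) remain valid.

\subsection{The second shift equation}
For functions of $u\in\R^n$, and possibly of $x\in\R$, write $F\approx F'$ if the derivatives of $\ln(F/F')$ vanish in all directions that preserve $\bar u$. By (a) and (b), these derivatives of $\ln F_n$ are meromorphic across all walls.

Take $n=2m+2$. Let $\mathcal W$ be the convex set of $u\in\R^n$ such that
\[
|u_1+u_2-\tfrac q2|<4q,\qquad u_3,\dots,u_{m+2}\in(0,\tfrac q2-\gamma),\qquad u_{m+3},\dots,u_n\in(\gamma,\tfrac q2).
\]
If $m$ is large, then $u\in\mathcal U_n$ and $(u,x,-x)\in\mathcal U_{n+2}$ for all $u\in\mathcal W$ and $x\in\R$. Indeed $\frac q2>\gamma$, so we can bring $u_1,u_2,x,-x$ into $(0,\frac q2)$ by adding multiples of $\gamma$. The total amount added is bounded independently of $m$. We compensate it by shifting some of $u_3,\dots,u_n$ by $\pm\gamma$.

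\begin{lemma}\label{lem:red}
For $m$ large, $F_{n+2}(u,x,-x)\approx F_n(u)$ and $F_{n+2}(u,x,q-x)\approx F_n(u)$ on $\mathcal W\times\R$.
\end{lemma}
\begin{proof}
First take $u_1-\gamma>u_2>\dots>u_n>x>0$, all small. For $x'\in[-x,x)$, the point $(u,x,x')$ is equivalent modulo $\gamma\mathcal Q_{n+2}$ to $(u-\gamma\epsilon_1,x,x'+\gamma)$, which lies in $\mathcal C_{n+2}$ and off the walls. So $F_{n+2}(u,x,x')$ is analytic in $x'\in[-x,x)$.

Consider the $\sln_{n+2}$ weights with $k=1$ and parameters $(u,x,x')$. They have
\[
\gamma s_n=x+x',\qquad \gamma s_{n+1}=x',\qquad \ps{Q-\alpha,e_{n+1}}=x-x'.
\]
By Lemma~\ref{lem:ana}, the moment $\E[\prod Z_i^{-s_i}]$ is analytic on the same interval. So is the right side of \eqref{eq:main} divided by $\prod\Gamma(s_i)\mu_i^{-s_i}$, which does not vanish there. Their ratio equals $F_{n+2}(u,x,x')$ for $x'>0$, hence also at $x'=-x$.

At that point $s_n=0$. The mass $Z_{n+1}$ is independent of $(Z_1,\dots,Z_{n-1})$, since the corresponding roots are orthogonal. So the moment is the $\sln_n$ moment with parameter $u$, times $\E[Z_{n+1}^{x/\gamma}]$.

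In \eqref{eq:main}, the factors $\Upsilon(u_j\pm x)$ cancel between numerator and denominator, and $\Gamma(s_n)\Upsilon(x+x')\to\gamma\Upsilon'(0)$. After division by $\Gamma(s_n)$, what remains is the $\sln_n$ formula times
\[
\frac{\gamma\,\Theta'(0)^2\,\Upsilon(2x)}{\Upsilon'(0)\Theta(x)\Theta(-x)}.
\]
By \eqref{eq:FZZ} we conclude that $F_{n+2}(u,x,-x)=F_n(u)$ on an open set.

This open set lies in the convex set $\{u\in\mathcal C_n,\ u_1>\gamma,\ 0<x<\gamma\}$. Both functions are defined on that set, and it meets $\mathcal W\times\R$. Distinct walls of $\R^{n+2}$ have distinct traces on the hyperplane $u_{n+1}+u_{n+2}=0$, because this linear form is not a combination of two forms defining walls. So the relation $\approx$ propagates to $\mathcal W\times\R$.

The second relation follows from the first by \eqref{eq:conj}, since $u\mapsto\frac q2-u$ preserves $\mathcal W$ up to a permutation of the coordinates.
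\end{proof}

\begin{proposition}\label{prop:shift2}
For $n$ even and large, $(\partial_{u_i}-\partial_{u_j})F_n=0$ on $\mathcal C_n$, off the walls, for all $i,j$.
\end{proposition}
\begin{proof}
Suppose that $u$ and $u+q\epsilon_1$ are in $\mathcal W$. By Lemma~\ref{lem:red} and the symmetry of $F_{n+2}$,
\[
F_n(u+q\epsilon_1)\approx F_{n+2}(u+q\epsilon_1,\,u_1,\,-u_1)=F_{n+2}(u,\,u_1+q,\,-u_1)\approx F_n(u).
\]
These restrictions make sense because $q\notin\gamma\Z$, so that for almost every $u$ the points involved lie on no wall.

Hence $f=(\partial_{u_1}-\partial_{u_2})\ln F_n$ is invariant under the shift by $q\epsilon_1$. Since $f(\check u)=-f(u)$, it is also invariant under the shift by $q\epsilon_2$.

Take a generic line in $\mathcal W$ with direction $\epsilon_1-\epsilon_2$ and $|u_1+u_2-\frac q2|<q$. Along it $f$ is meromorphic and has period $q$. By Proposition~\ref{prop:shift1} it also has period $\gamma$. The ratio $q/\gamma=1+2/\gamma^2$ is irrational, so $f$ is constant on the line. It is odd under $u\mapsto\check u$, so it is zero.

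Thus $f$ vanishes on an open subset of $\mathcal C_n$, and therefore on all of $\mathcal C_n$. The other pairs $(i,j)$ follow by symmetry.
\end{proof}

\subsection{Concluding the proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $k=1$]
For $n$ even and large, Proposition~\ref{prop:shift2} shows that $F_n$ depends only on $\bar u$ in the simplex $\{u_1>\dots>u_n>0,\ \bar u<\frac q2\}$.

Let $u_n=\gamma s_{n-1}$ tend to $0$. By Lemma~\ref{lem:ana}, the moment in \eqref{eq:U} tends to the $\sln_{n-1}$ moment. In \eqref{eq:main} we have $\gamma\Theta'(0)/\Theta(u_n)\sim\Gamma(s_{n-1})$, and the factors $\Upsilon(u_j\pm u_n)$ cancel. So, for every $n\geq2$,
\[
F_n(u_1,\dots,u_{n-1},0^+)=F_{n-1}(u_1,\dots,u_{n-1}),\qquad\text{with }F_1=1.
\]
By descending induction, $F_n,F_{n-1},\dots,F_1$ are one and the same function of $\bar u$. They are therefore all equal to $1$.

It remains to allow rational $\gamma^2$. The chaos masses of compact subsets of $\D\setminus\{0\}$ are continuous in probability in $(\gamma,\alpha,\kappa)$. By \eqref{eq:annulus} and the Whitney decomposition behind \eqref{eq:whitney}, the rest of $Z_i$ is locally uniformly small in probability. The negative moments are locally uniformly bounded. So both sides of \eqref{eq:main} are continuous in $\gamma$, and the formula holds for all $\gamma\in(0,\sqrt2)$.
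\end{proof}

From now on $\gamma\in(0,\sqrt2)$ is arbitrary.

\begin{proof}[Proof of Theorem~\ref{thm:refl}]
Take $n=2$, $k=1$ and $p=q-\kappa$ in \eqref{eq:main}, and restore $\mu_1$. Changing $p$ to $-p$ at fixed $\alpha$ replaces $(u_1,u_2)$ by $(\frac q2-u_2,\frac q2-u_1)$, which preserves $W$. Also $\Theta(\kappa/2)=\Theta(p/2)$. Comparing with Proposition~\ref{prop:refl}, we find that for a boundary insertion
\begin{equation}\label{eq:Nbdry}
N(p)=(\mu_i\Lambda)^{\frac p{4\gamma}}\,\Theta(p/2)\times\big(\text{an even meromorphic function of }p\big).
\end{equation}
Since $N$ does not depend on the rank or on the other insertions, the theorem follows from Proposition~\ref{prop:refl}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for all $k$]
By \eqref{eq:Nbdry}, the factor in (b) is meromorphic in $p$. So $F_n$ is meromorphic across the walls $\bar u=kq/2$. It equals $1$ for $\bar u<\frac q2$, hence everywhere on $\mathcal C_n$.
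\end{proof}

\end{document}
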